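\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\def\bbR{\mathbb{R}}
\def\E{\mathbb{E}}
\def\Var{\mathrm{Var}}
\def\tr{\mathrm{tr}\,}

\begin{document}
\title{On the fifth and eighth Busemann--Petty problems and the homothety conjecture in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a sharp affine isoperimetric inequality that compares an origin-symmetric convex body in $\bbR^n$ with its polar intersection body and with its floating bodies, for all $n$ larger than an absolute constant. In these dimensions it answers the fifth and the eighth problems of Busemann and Petty affirmatively, together with their $L_p$ and Orlicz analogues. It also proves the homothety conjecture for origin-symmetric bodies when the volume fraction cut off is at least $n^{-1/3}$. Neither smoothness nor closeness to a ball is assumed.
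\end{abstract}

\section{Introduction}

Much of affine convex geometry concerns the ways in which ellipsoids can be recognized among convex bodies. Affine isoperimetric inequalities do this through their equality cases. Central examples are the inequalities for the $L_p$ affine surface areas \cite{Lu} and for their Orlicz extensions \cite{Lud,LR}. The latter are integrals of functions of the centro-affine curvature, whose reciprocal is $h_K^{n+1}f_K$, where $h_K$ is the support function and $f_K$ the curvature function of $K$. Ye \cite{Ye} showed that a large class of them is monotone under Steiner symmetrization, and obtained the corresponding characterizations of ellipsoids.

Symmetrization needs a functional to increase. Some of the oldest conjectured characterizations of ellipsoids are instead equations, and no such functional is known for them. Let $K\subset\bbR^n$, $n\geq3$, be an origin-symmetric convex body, and let $|\cdot|$ denote volume in the appropriate dimension. In 1956, Busemann and Petty \cite{BP} asked whether each of the following conditions, for a constant $c$ and all $u\in S^{n-1}$, forces $K$ to be an ellipsoid:
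\begin{align}
h_K(u)\,|K\cap u^\perp|&=c &&\text{(fifth problem)},\label{BP5}\\
f_K(u)&=c\,|K\cap u^\perp|^{n+1}&&\text{(eighth problem)}.\label{BP8}
\end{align}
The {\it intersection body} $IK$ has radial function $|K\cap u^\perp|$. Thus (\ref{BP5}) says that $K$ is a dilate of the polar body $(IK)^\circ$, and (\ref{BP8}) says that $f_K^{n/(n+1)}$, the integrand of the affine surface area of $K$, is proportional to the integrand of the volume of $IK$. In the plane, all Radon curves satisfy (\ref{BP5}). Alfonseca, Nazarov, Ryabogin and Yaskin \cite{ANRY} solved both problems for bodies sufficiently close to a ball. To our knowledge, neither has been settled for all bodies in any dimension $n\geq3$. The related equation $I^2K=cK$ is variational, and it was solved by continuous Steiner symmetrization in \cite{MSY}.

A third problem comes from the geometric construction of the affine surface area \cite{SW1}. For $0<\delta<1/2$, the {\it floating body} $K_\delta$ is the intersection of all closed half-spaces that cut off volume $\delta|K|$ from $K$. The {\it homothety conjecture} of Sch\"utt and Werner \cite{SW2} asserts that only ellipsoids are homothetic to one of their floating bodies. It is known when $\delta$ is below a threshold depending on $K$, and for $\ell_p$ balls, by work of Stancu \cite{St} and of Werner and Ye \cite{WY}. In the plane it holds for symmetric bodies near the disk, and it can fail without symmetry \cite{ANRSY}.

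After rescaling, $K_\delta$ tends to $(IK)^\circ$ as $\delta\to1/2$. We therefore put
$$W_\delta(K)=K_\delta\quad(0<\delta<1/2),\qquad W_{1/2}(K)=(IK)^\circ .$$
Our main results are the following.

\vskip 2mm\noindent{\bf Theorem A.} {\em There are absolute constants $n_0$ and $c>0$ with the following property. Let $n\geq n_0$ and $n^{-1/3}\leq\delta\leq1/2$. Let $K\subset\bbR^n$ be an origin-symmetric convex body and $W=W_\delta(K)$. Then there is an origin-symmetric ellipsoid $\mathcal E$ with $|\mathcal E|=|K|$ such that
\begin{equation}\label{main}
\frac{n}{|W^\circ|}\int_{W^\circ}\log\frac{h_K(y)}{h_W(y)}\,dy-\log\frac{|K|}{|W|}\ \geq\ c\left(\frac{|K\triangle\mathcal E|}{|K|}\right)^2 .
\end{equation}
In particular, the left-hand side is nonnegative, and it vanishes exactly for ellipsoids.}

\vskip 2mm\noindent{\bf Theorem B.} {\em Let $n\geq n_0$. An origin-symmetric convex body $K\subset\bbR^n$ is an ellipsoid as soon as one of the following holds.

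\vskip 1mm\noindent (i). $K$ satisfies (\ref{BP5}).

\vskip 1mm\noindent (ii). $K$ has a curvature function and satisfies (\ref{BP8}).

\vskip 1mm\noindent (iii). $K_\delta$ is homothetic to $K$ for some $\delta\in[n^{-1/3},1/2)$.}

\vskip 2mm
Corollary \ref{cor:Orlicz} extends (ii) to $L_p$ and Orlicz curvature equations. We have not computed $n_0$. The dimensions $3\leq n<n_0$, and the homothety problem for $\delta<n^{-1/3}$, are not settled here.

The proof shows that $K\mapsto W_\delta(K)$ shrinks a suitable distance to the ball, for {\it every} symmetric body in isotropic position. Contraction near the ball, based on the decay of spherical harmonic multipliers, is the idea of \cite{FNRZ,ANRY}. That sections and floating bodies are almost round in most directions is the central limit phenomenon for convex bodies \cite{ABP}; second order versions and links with the Poincar\'e inequality appear in \cite{BCG,JLV}. Information about most directions is not enough for our purpose, because the volume of a body may be carried by exponentially few directions. We overcome this by using the Hellinger distance between cone measures, which the Blaschke--Santal\'o inequality controls with constants independent of $n$. The deepest external ingredient is Klartag's logarithmic bound \cite{Kl} in the Kannan--Lov\'asz--Simonovits problem.

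Section 2 fixes notation, lists the results we quote, and proves some moment estimates. Section 3 contains the proofs of Theorems A and B. For unexplained facts we refer to \cite{Sch,BGVV,Gr}.

\section{Background and Notations}

All convex bodies are origin-symmetric, and $n\geq100$. The letters $c,C$ denote positive absolute constants. We write
$$a\lesssim b\quad\text{if}\quad a\leq C(\log n)^C\,b .$$
Let $B$ be the Euclidean unit ball and $\sigma$ the uniform probability measure on $S^{n-1}$. Integrals with no indicated domain, and the norms $\|\cdot\|_p$, refer to $\sigma$. The symbols $\nabla,\nabla^2,\Delta$ denote spherical derivatives, and $\pi_k$ is the projection onto the spherical harmonics of degree $k$, on which $-\Delta=k(k+n-2)$. For $b\in C^2(S^{n-1})$ with mean zero, the spectral gap and Bochner's formula give
\begin{equation}\label{sphere}
\|b\|_2\leq\frac{\|\Delta b\|_2}{n-1},\qquad \|\nabla b\|_2\leq\|\Delta b\|_2,\qquad \int|\nabla^2b|_{HS}^2\leq\|\Delta b\|_2^2 .
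\end{equation}

Let $L$ be a convex body with radial function $\rho_L$, so that $\rho_{L^\circ}=1/h_L$. Put
$$v(L)=\frac{|L|}{|B|}=\int\rho_L^n,\qquad U_L=\frac{\rho_L^n}{v(L)} .$$
Then $U_L\,d\sigma$ is the law of the direction of a uniform random point of $L$. We use the two quantities
$$\eta(L)=\big\|\sqrt{U_L}-1\big\|_2,\qquad d(L)=-\log\big(v(L)v(L^\circ)\big).$$
Both are invariant under dilations and continuous in $L$. We have $\eta(L)\leq\sqrt2$ and, by the Cauchy--Schwarz inequality, $\|U_L-1\|_1\leq2\eta(L)$. The Blaschke--Santal\'o inequality states that $d(L)\geq0$. If $h=h_L\in C^2(S^{n-1})$, then $\nabla^2h+hI$ is positive semi-definite, $|\nabla h|\leq\max h$, and $v(L)=\int h\det(\nabla^2h+hI)$.

The following results will be quoted. A random vector is {\it isotropic} if it has mean zero and identity covariance.

\vskip 1mm\noindent{\bf (F1)} (Busemann \cite{Bu}; Meyer and Reisner \cite{MR}.) The body $IK$ is convex. For $\delta<1/2$, every hyperplane cutting off volume $\delta|K|$ from $K$ supports $K_\delta$.

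\vskip 1mm\noindent{\bf (F2)} (Klartag \cite{Kl}.) An isotropic log-concave vector $Z$ in $\bbR^n$ satisfies $\Var f(Z)\leq C\log n\,\E|\mathrm{grad}f(Z)|^2$ for smooth $f$. The isotropic constant of a convex body in $\bbR^n$ is at most $C\sqrt{\log n}$.

\vskip 1mm\noindent{\bf (F3)} (Bourgain \cite{Bo}.) If $X$ is uniform on a convex body and $f$ is a polynomial of degree at most $2$, then $(\E|f(X)|^q)^{1/q}\leq C(\E f(X)^2)^{1/2}$ for $2\leq q\leq32$.

\vskip 1mm\noindent{\bf (F4)} (Hensley \cite{He}; see also \cite{BGVV}.) An even log-concave density $p$ on $\bbR$ with variance $R^2$ satisfies $1/(\sqrt{12}R)\leq p(0)\leq1/(\sqrt2R)$. Isotropic log-concave densities on $\bbR^m$ are bounded by a constant depending only on $m$.

\vskip 2mm
Call $K$ {\it normalized} if $|K|=|B|$ and a uniform random point $X$ of $K$ has covariance $(R^2/n)I$, where $R^2=\E|X|^2$. Every body has a normalized linear image. Since the ball minimizes $\E|X|^2$ for given volume, (F2) yields
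$$1/2\leq R\lesssim1 .$$
Below, $Y_k$ stands for an arbitrary homogeneous harmonic polynomial of degree $k$ with $\|Y_k\|_2=1$.

\begin{lemma}\label{lem:moments}
Let $K$ be normalized and $\rho=\rho_K$.

\noindent (i). $\Var|X|^2\lesssim1/n$ and $\E\big[(|X|^2-R^2)^2Y_2(X)^2\big]\lesssim1/n$.

\noindent (ii). $\int\rho^{n+4}Y_2^2\lesssim1$, \ $\int\rho^{n+8}Y_4^2\lesssim n$, \ and \ $\int\rho^{n+4}(\rho^2-R^2)^2Y_2^2\lesssim1/n$.

\noindent (iii). Let $\tau(t)=t^2/(1-t^2)$. For every $e\in S^{n-1}$ and $1\leq j\leq8$,
$$\int\rho(\xi)^n\,\tau(\langle\xi,e\rangle)^j\,d\sigma(\xi)\leq Cn^{-j}.$$
\end{lemma}

\noindent{\bf Proof.} The vector $Z=\sqrt nX/R$ is even, isotropic and log-concave. For a traceless symmetric tensor $T$ of order $k$, write $T[z]=T(z,\dots,z)$ and $T_i=T(e_i,\cdot,\dots,\cdot)$. The $T_i$ are traceless and symmetric, $\partial_iT[z]=kT_i[z]$, and $\sum_i|T_i|_{HS}^2=|T|_{HS}^2$.

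For $k=1,2,3$ we have $\E T[Z]=0$, by evenness or isotropy. Hence (F2) and induction give $\E T[Z]^2\lesssim|T|_{HS}^2$. For $k=4$, the same step gives $\Var\,T[Z]\lesssim|T|_{HS}^2$, while
$$|\E T[Z]|=\Big|\sum_i\E Z_iT_i[Z]\Big|\lesssim\sum_i|T_i|_{HS}\leq\sqrt n\,|T|_{HS}.$$
Now $Y_k=T[\cdot]$ for such a tensor with $|T|_{HS}^2=n(n+2)\cdots(n+2k-2)/k!$. Consequently,
$$\E Y_2(X)^2\lesssim1,\qquad \E Y_4(X)^2\lesssim n .$$
Also $\Var|Z|^2\lesssim n$ by (F2). Part (i) follows from these bounds, the Cauchy--Schwarz inequality and (F3).

In polar coordinates, $\E Y_k(X)^2=\frac n{n+2k}\int\rho^{n+2k}Y_k^2$, which proves the first two bounds in (ii). Jensen's inequality along each ray gives
$$\E\big[(|X|^2-R^2)^2Y_2(X)^2\big]\geq\frac n{n+4}\int\rho^{n+4}\Big(\frac{n+4}{n+6}\rho^2-R^2\Big)^2Y_2^2 .$$
Since $|\rho^2-R^2|\leq2|\frac{n+4}{n+6}\rho^2-R^2|+2R^2/n$, the third bound follows.

For (iii), let $Z'$ be the projection of $Z$ onto $e^\perp$. The integral equals $\E(|\langle Z,e\rangle|/|Z'|)^{2j}$. Choose $N=\lfloor(n-1)/33\rfloor$ mutually orthogonal $33$-dimensional subspaces of $e^\perp$, and let $Z^{(1)},\dots,Z^{(N)}$ be the projections of $Z$ onto them. These are isotropic and log-concave, so $\E|Z^{(i)}|^{-32}\leq C$ by (F4). By convexity, $|Z'|^{-32}\leq N^{-17}\sum_i|Z^{(i)}|^{-32}$. Thus $\E|Z'|^{-32}\leq Cn^{-16}$. As $\E\langle Z,e\rangle^{32}\leq C$, the Cauchy--Schwarz inequality gives the case $j=8$, and H\"older's inequality gives the others. \hfill$\Box$

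\section{Main Results}

\subsection{The distance to the ball under polarity}

We begin with two estimates whose constants do not depend on the dimension.

\begin{lemma}\label{lem:Laplace}
Let $W$ be a convex body with $h_W\in C^2(S^{n-1})$, and suppose that $\beta=\|\Delta h_W\|_2/\int h_W$ is at most $1/20$. Then
$$d(W)+\eta(W^\circ)^2\leq216\,\beta^2 .$$
\end{lemma}

\noindent{\bf Proof.} If $A$ is a symmetric matrix and $I+A$ is positive semi-definite, then
\begin{equation}\label{det}
\det(I+A)\geq1+\tr A-(\tr A)^2-5|A|_{HS}^2 .
\end{equation}
Indeed, for $|A|_{HS}\leq1/2$ we have $\log\det(I+A)\geq\tr A-|A|_{HS}^2$. For $|A|_{HS}\geq1/2$ the right-hand side of (\ref{det}) is nonpositive, because $1+x-x^2\leq5/4$.

Dilate $W$ so that $h=h_W=1+b$ with $\int b=0$. Apply (\ref{det}) to the $n\times n$ matrix $A=bI+(\nabla^2b\oplus0)$, for which $\det(I+A)=h\det(\nabla^2h+hI)$. Its trace $nb+\Delta b$ has mean zero. By (\ref{sphere}), both $\tr A$ and $|A|_{HS}$ have $L^2$ norm at most $3\beta$. Hence
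$$v(W)\geq1-54\beta^2 .$$
Jensen's inequality gives $\int h^{-n/2}\geq1$ and $v(W^\circ)=\int h^{-n}\geq1$. So $d(W)\leq-\log v(W)\leq108\beta^2$. Finally, $v(W^\circ)\leq1/v(W)$ implies
$$\eta(W^\circ)^2=2-2\,v(W^\circ)^{-1/2}\int h^{-n/2}\leq2-2\sqrt{v(W)}\leq108\beta^2 .\eqno\Box$$

\begin{lemma}\label{lem:polar}
Every convex body $K$ satisfies $\eta(K)^2\leq C\big(\eta(K^\circ)^2+d(K)\big)$.
\end{lemma}

\noindent{\bf Proof.} Since $\eta(K)^2\leq2$, we may assume $\eta(K^\circ)\leq1/4$ and $d=d(K)\leq1$. Dilate $K$ so that $v(K^\circ)=1$, and put $U=\rho_K^n$, $V=h_K^{-n}$. Then $\int U=e^{-d}$, $\int V=1$, and
$$\int(1-V)_+=\int(V-1)_+\leq1/4 .$$
For $\lambda>0$, apply the Blaschke--Santal\'o inequality to the convex hull of $K$ and $\lambda^{1/n}B$, whose polar body is $K^\circ\cap\lambda^{-1/n}B$. This gives
\begin{equation}\label{BSlambda}
\int\max(U,\lambda)\leq\Big(\int\min(V,1/\lambda)\Big)^{-1}.
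\end{equation}
For $1\leq\lambda\leq2$, let $x=\int(1/\lambda-V)_+\leq1/4$. Then (\ref{BSlambda}) yields
$$\int(U-\lambda)_+\leq\frac1{1/\lambda-x}-\lambda\leq8\int(1/\lambda-V)_+ .$$
For $1/2\leq\lambda\leq1$, let $y=\int(V-1/\lambda)_+\leq1/4$. Then (\ref{BSlambda}) yields
$$\int(\lambda-U)_+\leq\frac1{1-y}-e^{-d}\leq2\int(V-1/\lambda)_++d .$$
Define
$$\Theta(z)=\int_1^2(z-\lambda)_+\,d\lambda+\int_{1/2}^1(\lambda-z)_+\,d\lambda,\qquad z\geq0 .$$
Integrating the two inequalities in $\lambda$, and substituting $1/\lambda$ for $\lambda$ on their right-hand sides, we obtain
$$\int\Theta(U)\leq32\int\Theta(V)+d .$$
The function $\Theta$ equals $(z-1)^2/2$ on $[1/2,2]$, is positive for $z\neq1$, and grows linearly at infinity. It is therefore comparable to $(\sqrt z-1)^2$ on $[0,\infty)$, and
$$\|\sqrt U-1\|_2^2\leq C(\eta(K^\circ)^2+d).$$
It remains to observe that $\|\sqrt{U_K}-\sqrt U\|_2=1-e^{-d/2}\leq\sqrt d$. \hfill$\Box$

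\subsection{The maps $W_\delta$ contract the distance to the ball}

Let $K$ be normalized. The characteristic function of $\sqrt n\langle X,u\rangle$ is
$$\varphi_s(u)=\E\cos\big(s\sqrt n\langle X,u\rangle\big),\qquad u\in S^{n-1}.$$

\begin{theorem}\label{thm:smoothing}
For every normalized convex body $K$,
$$\int_0^\infty(1+s^2)\,\|\Delta\varphi_s\|_2^2\,ds\lesssim\frac{\eta(K)^2}n .$$
\end{theorem}

\noindent{\bf Proof.} Write $\rho=\rho_K$ and $\eta=\eta(K)$. We shall repeatedly use two elementary facts. First, since $|\rho^n-1|=|\rho^{n/2}-1|(\rho^{n/2}+1)$, every function $\chi$ satisfies
\begin{equation}\label{CS}
\Big(\int|\rho^n-1|\,|\chi|\Big)^2\leq2\eta^2\int(1+\rho^n)\chi^2 .
\end{equation}
Second, treating $\rho\geq1$ and $\rho<1$ separately,
\begin{equation}\label{ray}
\Big|\int_1^\rho(1+r^{-6})\,nr^{n-1}dr\Big|\leq3\,|\rho^n-1| .
\end{equation}

\vskip 1mm\noindent{\it Step 1: an expansion.} Let $\nu$ be the uniform probability measure on $K$ minus that on $B$. Thus
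$$\int_{\bbR^n}f\,d\nu=\int_{S^{n-1}}\int_1^{\rho(\xi)}f(r\xi)\,nr^{n-1}dr\,d\sigma(\xi),$$
with an oriented inner integral. Let $G$ be a standard Gaussian vector in $\bbR^n$, and put
$$\mathcal G(s)=\E\,\big\|\Delta\varphi_{s|G|/\sqrt n}\big\|_2^2 .$$
By Jensen's inequality, $\E(|G|/\sqrt n)^{-j-1}\geq1$ for $j=0,2$. A change of the variable $s$ therefore shows that it suffices to prove
\begin{equation}\label{goal}
\int_0^\infty(1+s^2)\,\mathcal G(s)\,ds\lesssim\eta^2/n .
\end{equation}

Write $x=r\xi$, $x'=r'\xi'$ and $t=\langle\xi,\xi'\rangle$. On functions of $t$, the spherical Laplacian in either $\xi$ or $\xi'$ acts as $D=(1-t^2)\partial_t^2-(n-1)t\partial_t$. In particular, the angular Laplacians of $\cos(s\langle x,y\rangle)$ in $x$ and in $y$ coincide. The ball contributes nothing to $\Delta\varphi_s$, and
$$\E\big[\cos(s\langle x,G\rangle)\cos(s\langle x',G\rangle)\big]=e^{-s^2(r^2+r'^2)/2}\cosh(s^2rr't).$$
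It follows that $\mathcal G=\sum_{m\geq1}\mathcal G_m$, where
\begin{equation}\label{Gm}
\mathcal G_m(s)=\iint e^{-s^2(r^2+r'^2)/2}\,\frac{(s^2rr')^{2m}}{(2m)!}\,D^2(t^{2m})\,d\nu(x)\,d\nu(x').
\end{equation}
For fixed $s$ the series converges absolutely, since $\nu$ has compact support. Put
$$F_{m,s}(\xi)=\int_1^{\rho(\xi)}r^{2m}e^{-s^2r^2/2}\,nr^{n-1}dr .$$
The Funk--Hecke multiplier of $t^2$ in degree $2$ is $\frac2{n(n+2)}$. Those of $t^4$ in degrees $2$ and $4$ are $\frac{12}{n(n+2)(n+4)}$ and $\frac{24}{n(n+2)(n+4)(n+6)}$. In all other positive degrees the multipliers vanish. Hence
\begin{align}
\mathcal G_1(s)&\leq Cs^4\|\pi_2F_{1,s}\|_2^2,\label{G1}\\
\mathcal G_2(s)&\leq Cs^8\big(n^{-1}\|\pi_2F_{2,s}\|_2^2+n^{-2}\|\pi_4F_{2,s}\|_2^2\big).\label{G2}
\end{align}

\vskip 1mm\noindent{\it Step 2: the terms $m\geq3$.} From $Dt^k=k(k-1)t^{k-2}-k(k+n-2)t^k$ we get
$$|D^2(t^{2m})|\leq Cm^4(1+n^2t^4)\,t^{2m-4}.$$
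Since $r^2+r'^2\geq2rr'$, for $j=0,2$ we have
$$\int_0^\infty s^je^{-s^2(r^2+r'^2)/2}\frac{(s^2rr')^{2m}}{(2m)!}\,ds\leq\frac{\Gamma(2m+\frac{j+1}2)}{2\,(2m)!\,(rr')^{(j+1)/2}}\leq Cm(1+r^{-6})(1+r'^{-6}).$$
Insert these bounds in (\ref{Gm}) and integrate along rays using (\ref{ray}). We find
\begin{equation}\label{tail}
\int_0^\infty(1+s^2)\sum_{m\geq3}|\mathcal G_m|\,ds\leq C\iint|\rho(\xi)^n-1|\,|\rho(\xi')^n-1|\,\kappa(t)\,d\sigma(\xi)\,d\sigma(\xi'),
\end{equation}
where, with $\tau=t^2/(1-t^2)$,
$$\kappa(t)=(1+n^2t^4)\sum_{m\geq3}m^5t^{2m-4}\leq C(\tau+n^2\tau^3)(1+\tau^5).$$
Lemma \ref{lem:moments}(iii), applied to $K$ and to $B$, gives
$$\int\big(1+\rho(\xi')^n\big)\,\kappa(\langle\xi,\xi'\rangle)\,d\sigma(\xi')\leq C/n\qquad\text{for every }\xi .$$
With $a=\rho(\xi)^{n/2}$ and $a'=\rho(\xi')^{n/2}$, we have
$$|a^2-1|\,|a'^2-1|\leq(a-1)^2(1+a'^2)+(a'-1)^2(1+a^2).$$
Therefore (\ref{tail}) is at most $C\eta^2/n$.

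\vskip 1mm\noindent{\it Step 3: the term $m=2$.} For all $r,s>0$,
$$\sqrt{1+s^2}\,s^4r^4e^{-s^2r^2/2}\leq C(1+s)^{-1}(1+r^{-6}).$$
By (\ref{ray}), $\sqrt{1+s^2}\,s^4|F_{2,s}|\leq C(1+s)^{-1}|\rho^n-1|$. Test against $Y_k$ for $k=2,4$, and use (\ref{CS}), the inequality $\rho^n\leq1+\rho^{n+2k}$, and Lemma \ref{lem:moments}(ii). This gives
$$(1+s^2)s^8\|\pi_2F_{2,s}\|_2^2\lesssim\frac{\eta^2}{(1+s)^2},\qquad(1+s^2)s^8\|\pi_4F_{2,s}\|_2^2\lesssim\frac{n\,\eta^2}{(1+s)^2}.$$
By (\ref{G2}), $\int_0^\infty(1+s^2)\mathcal G_2\,ds\lesssim\eta^2/n$.

\vskip 1mm\noindent{\it Step 4: the term $m=1$.} By (\ref{G1}), it remains to prove that for every $Y_2$,
\begin{equation}\label{deg2}
S:=(1+s)\sqrt{1+s^2}\,s^2\,\Big|\int F_{1,s}Y_2\Big|\lesssim\frac\eta{\sqrt n}.
\end{equation}
The covariance of $X$ is scalar, so $\int\rho^{n+2}Y_2=0$. Also $\int Y_2=0$. Hence, for either choice $\ell\in\{0,1\}$,
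$$\int F_{1,s}Y_2=\int Y_2(\xi)\int_\ell^{\rho(\xi)}r^2\big(e^{-s^2r^2/2}-e^{-s^2R^2/2}\big)\,nr^{n-1}dr\,d\sigma(\xi).$$
The difference of exponentials is at most $\frac12s^2|r^2-R^2|\,e^{-s^2\min(r,R)^2/2}$ in absolute value. As $R\geq1/2$, we obtain
\begin{equation}\label{S}
S\leq C\int|Y_2(\xi)|\,\Big|\int_\ell^{\rho(\xi)}|r^2-R^2|\,(r^2+r^{-4})\,nr^{n-1}dr\Big|\,d\sigma(\xi).
\end{equation}

Suppose first that $\eta\geq1/2$, and take $\ell=0$. Then
$$S\leq C\,\E\Big[\big||X|^2-R^2\big|\,|Y_2(X)|\,(1+|X|^{-6})\Big].$$
Since $|K|=|B|$, comparison with the ball gives $\E|X|^{-12}\leq n/(n-12)$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:moments}(i), $S\lesssim n^{-1/2}$. This proves (\ref{deg2}) in this case.

Now suppose that $\eta<1/2$. Then $|K\cap B|/|B|\geq1-\eta>1/2$, while $(1-2/n)^n<1/4$. So $1-2/n\leq|X|\leq1$ with probability at least $1/4$. Together with $\Var|X|^2\lesssim1/n$, this gives
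$$|R^2-1|\lesssim n^{-1/2}.$$
Take $\ell=1$ in (\ref{S}). If $\rho\leq1$, use $|r^2-R^2|\leq|1-R^2|+2(1-r)$, and note that the mean of $1-r$ on $[\rho,1]$ with respect to $r^{n-5}dr$ is at most $1/(n-3)$. If $\rho>1$, use $|r^2-R^2|\leq|1-R^2|+|\rho^2-R^2|$ on $[1,\rho]$. The result is
$$S\lesssim\int|\rho^n-1|\,\omega\,|Y_2|,\qquad\omega=\begin{cases}n^{-1/2},&\rho\leq1,\\ \rho^2\big(n^{-1/2}+|\rho^2-R^2|\big),&\rho>1.\end{cases}$$
By Lemma \ref{lem:moments}(ii), $\int(1+\rho^n)\omega^2Y_2^2\lesssim1/n$. Now (\ref{CS}) gives (\ref{deg2}). This completes the proof of (\ref{goal}). \hfill$\Box$

\begin{theorem}\label{thm:contraction}
Let $n$ be sufficiently large and $n^{-1/3}\leq\delta\leq1/2$. If $K$ is normalized and $W=W_\delta(K)$, then
$$d(W)+\eta(W^\circ)^2\lesssim\frac{\eta(K)^2}{\delta^2n}.$$
\end{theorem}

\noindent{\bf Remark.} Since $\eta(K)\leq\sqrt2$ always, the case $\delta=1/2$ shows that the intersection body of {\it any} symmetric convex body differs from an ellipsoid by a fraction $\lesssim n^{-1/2}$ of its volume.

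\vskip 2mm\noindent{\bf Proof of Theorem \ref{thm:contraction}.} The body $W_\delta(K)$ depends continuously on $K$. Moreover, $K$ is a limit of normalized bodies with $C^\infty$ boundary and positive curvature. We may thus assume that $K$ is such a body. Let $p(u,\cdot)$ be the density of $\sqrt n\langle X,u\rangle$. It is even and log-concave, has variance $R^2$, and
$$p(u,z)=\frac1\pi\int_0^\infty\varphi_s(u)\cos(sz)\,ds .$$
The Fourier transform of a polynomial times the indicator of $K$ is $O(|y|^{-(n+1)/2})$; see \cite[Chapter VIII]{Stein}. So $p$ is $C^2$ in $(u,z)$, and we may differentiate twice under the integral. With $\nabla$ and $\Delta$ acting on $u$, we get
$$|\Delta p(u,z)|+|\nabla p(u,z)|\leq M(u):=\int_0^\infty\big(|\Delta\varphi_s(u)|+|\nabla\varphi_s(u)|\big)\,ds$$
for all $z$. Minkowski's integral inequality, (\ref{sphere}), the Cauchy--Schwarz inequality in $s$, and Theorem \ref{thm:smoothing} give
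$$\|M\|_2\lesssim\eta(K)/\sqrt n .$$
We claim that $h_W\in C^2(S^{n-1})$ and
\begin{equation}\label{claim}
|\Delta h_W|\lesssim\delta^{-1}M\,\min h_W .
\end{equation}
This implies the theorem. Indeed, the number $\beta$ in Lemma \ref{lem:Laplace} then satisfies $\beta\lesssim\delta^{-1}n^{-1/2}\eta(K)\leq\sqrt2\,n^{-1/6}$, so that lemma applies for large $n$.

Let $\delta=1/2$. By (F1), $h=1/p(\cdot,0)$ is a support function proportional to $h_W$. By (F4), $\sqrt2R\leq h\leq\sqrt{12}R$, and hence $|\nabla h|\leq\sqrt{12}R$. The identity $\Delta h=-h^2\Delta p-2h\langle\nabla h,\nabla p\rangle$ now gives (\ref{claim}).

Let $\delta<1/2$, and put $H(u,z)=\int_0^zp(u,z')\,dz'$. By (F1), the function $q=\sqrt n\,h_W$ solves $H(u,q(u))=1/2-\delta$. It is $C^2$ by the implicit function theorem. Differentiating, we find, at $z=q(u)$,
\begin{equation}\label{implicit}
p\,\nabla q=-\nabla H,\qquad p\,\Delta q=-\Delta H-2\langle\nabla p,\nabla q\rangle+\frac{\partial_zp}p\langle\nabla H,\nabla q\rangle .
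\end{equation}
Here $|\Delta H|+|\nabla H|\leq qM$ and $|\nabla q|\leq\max q$.

Fix $u$ and write $p_0=p(u,0)$. By log-concavity, the hazard rate $p(z)/\int_z^\infty p$ is nondecreasing, and it equals $2p_0$ at $z=0$. Therefore
$$p(q)\geq2\delta p_0,\qquad\frac{1/2-\delta}{p_0}\leq q\leq\frac{\log(1/(2\delta))}{2p_0},$$
where the lower bound for $q$ uses $p\leq p_0$. Since $\log(1/(2\delta))\leq C(1-2\delta)\log n$ in our range of $\delta$, (F4) gives
$$1/p(q)\lesssim1/\delta,\qquad\max q\lesssim\min q\lesssim1 .$$
Also, with $\gamma=|\partial_zp(q)|/p(q)$, log-concavity gives $p(z)\leq p(q)e^{-\gamma(z-q)}$ for $z\geq q$. Integrating over $z\geq q$, we obtain $\gamma\leq p(q)/\delta$. Substitution in (\ref{implicit}) yields
$$|\Delta q|\leq\frac{3M\max q}{p(q)}+\frac{M(\max q)^2}\delta\lesssim\delta^{-1}M\min q,$$
which is (\ref{claim}). \hfill$\Box$

\subsection{The affine isoperimetric inequality and its consequences}

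\noindent{\bf Proof of Theorem A.} Let $\mathcal D$ be the left-hand side of (\ref{main}). It does not change when $W$ alone is dilated, or when the same invertible linear map is applied to $K$ and $W$. For every such map $T$, the body $W_\delta(TK)$ is a dilate of $TW_\delta(K)$. We may therefore assume that $K$ is normalized.

Put $P=U_{W^\circ}$ and $Q=U_{K^\circ}$. In polar coordinates,
\begin{equation}\label{polarD}
\mathcal D=n\int P\log\frac{h_K}{h_W}-\log\frac{|K|}{|W|}.
\end{equation}
Since $(h_K/h_W)^n=P\,v(W^\circ)/(Q\,v(K^\circ))$, this can be written as
$$\mathcal D=\int P\log\frac PQ+d(K)-d(W).$$
From $\log x\geq2(1-x^{-1/2})$ we get $\int P\log(P/Q)\geq\|\sqrt P-\sqrt Q\|_2^2$. Lemma \ref{lem:polar}, the triangle inequality and $d(K)\geq0$ now give
\begin{align*}
\eta(K)^2&\leq C\Big(\|\sqrt P-\sqrt Q\|_2^2+d(K)+\eta(W^\circ)^2\Big)\\
&\leq C\Big(\mathcal D+d(W)+\eta(W^\circ)^2\Big).
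\end{align*}
By Theorem \ref{thm:contraction}, the last two terms together contribute at most
$$C(\log n)^Cn^{-1/3}\,\eta(K)^2 .$$
For $n\geq n_0$ this is at most $\eta(K)^2/2$, and so $\eta(K)^2\leq C\mathcal D$. Since
$$|K\triangle B|/|K|=\|\rho_K^n-1\|_1\leq2\eta(K),$$
inequality (\ref{main}) holds with $\mathcal E=B$. In particular, $\mathcal D=0$ forces $K$ to be an ellipsoid. Conversely, if $K$ is an ellipsoid, then $W$ is a dilate of $K$ and $\mathcal D=0$. \hfill$\Box$

\vskip 2mm
We next treat curvature equations of Orlicz type.

\begin{corollary}\label{cor:Orlicz}
Let $n\geq n_0$, $n^{-1/3}\leq\delta\leq1/2$ and $W=W_\delta(K)$. Let $\psi:(0,\infty)\to(0,\infty)$ be nondecreasing. If $K$ has a curvature function and
$$f_K=h_W^{-(n+1)}\,\psi(h_K/h_W)$$
almost everywhere, then $K$ is an ellipsoid. In particular, for every $p\geq1$, only ellipsoids satisfy
\begin{equation}\label{Lp}
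h_K(u)^{1-p}f_K(u)=c\,|K\cap u^\perp|^{n+p}.
\end{equation}
\end{corollary}

\noindent{\bf Remark.} The left-hand side of (\ref{Lp}) is Lutwak's $L_p$ curvature function \cite{Lu}. The case $p=1$ is (\ref{BP8}), and the formal limit $p\to\infty$ is (\ref{BP5}).

\vskip 2mm\noindent{\bf Proof of Corollary \ref{cor:Orlicz}.} Put $g=h_K/h_W$ and $P=U_{W^\circ}$. The volume formula and Minkowski's first inequality read
\begin{align*}
v(K)&=\int h_Kf_K=v(W^\circ)\int g\,\psi(g)P,\\
v(K)^{\frac{n-1}n}v(W)^{\frac1n}&\leq\int h_Wf_K=v(W^\circ)\int\psi(g)P .
\end{align*}
As $\psi$ is nondecreasing, Chebyshev's integral inequality for the probability measure $P\,d\sigma$ gives
$$\int gP\leq\frac{\int g\,\psi(g)P}{\int\psi(g)P}\leq\Big(\frac{|K|}{|W|}\Big)^{1/n}.$$
By Jensen's inequality and (\ref{polarD}), $\mathcal D\leq0$. Theorem A shows that $K$ is an ellipsoid. For (\ref{Lp}), take $\delta=1/2$, so that $1/h_W(u)=|K\cap u^\perp|$, and $\psi(x)=cx^{p-1}$. \hfill$\Box$

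\vskip 2mm\noindent{\bf Proof of Theorem B.} Under (i), $K$ is a dilate of $W_{1/2}(K)$. Under (iii), $K$ is a dilate of $K_\delta$, because both bodies are origin-symmetric. In either case $h_K/h_W$ is constant, so $\mathcal D=0$ and Theorem A applies. Part (ii) is the case $p=1$ of (\ref{Lp}). \hfill$\Box$

\vskip 2mm
Theorem A also gives a stable form of parts (i) and (iii).

\begin{corollary}
Let $n\geq n_0$, $n^{-1/3}\leq\delta\leq1/2$ and $W=W_\delta(K)$. If $aW\subset K\subset e^{\varepsilon}aW$ for some $a>0$ and $\varepsilon\geq0$, then there is an origin-symmetric ellipsoid $\mathcal E$ with
$$|K\triangle\mathcal E|\leq C\sqrt{n\varepsilon}\,|K| .$$
\end{corollary}

\noindent{\bf Proof.} We have $h_K/h_W\leq e^\varepsilon a$ and $|K|\geq a^n|W|$. Hence $\mathcal D\leq n\varepsilon$, and (\ref{main}) gives the assertion. \hfill$\Box$

\begin{thebibliography}{99}
\small
\bibitem{ANRSY} M.~A. Alfonseca, F. Nazarov, D. Ryabogin, A. Stancu and V. Yaskin, {\it On the homothety conjecture for convex bodies of flotation on a plane}, preprint.
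\bibitem{ANRY} M.~A. Alfonseca, F. Nazarov, D. Ryabogin and V. Yaskin, {\it A solution to the fifth and the eighth Busemann--Petty problems in a small neighborhood of the Euclidean ball}, Adv. Math. 390 (2021), 107920.
\bibitem{ABP} M. Anttila, K. Ball and I. Perissinaki, {\it The central limit problem for convex bodies}, Trans. Amer. Math. Soc. 355 (2003).
\bibitem{BCG} S.~G. Bobkov, G.~P. Chistyakov and F. G\"otze, {\it Normal approximation for weighted sums under a second-order correlation condition}, Ann. Probab. 48 (2020).
\bibitem{Bo} J. Bourgain, {\it On the distribution of polynomials on high dimensional convex sets}, Lecture Notes in Math. 1469, Springer, 1991.
\bibitem{BGVV} S. Brazitikos, A. Giannopoulos, P. Valettas and B.-H. Vritsiou, {\it Geometry of Isotropic Convex Bodies}, Amer. Math. Soc., 2014.
\bibitem{Bu} H. Busemann, {\it A theorem on convex bodies of the Brunn--Minkowski type}, Proc. Nat. Acad. Sci. USA 35 (1949).
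\bibitem{BP} H. Busemann and C.~M. Petty, {\it Problems on convex bodies}, Math. Scand. 4 (1956), 88--94.
\bibitem{FNRZ} A. Fish, F. Nazarov, D. Ryabogin and A. Zvavitch, {\it The unit ball is an attractor of the intersection body operator}, Adv. Math. 226 (2011).
\bibitem{Gr} H. Groemer, {\it Geometric Applications of Fourier Series and Spherical Harmonics}, Cambridge Univ. Press, 1996.
\bibitem{He} D. Hensley, {\it Slicing convex bodies---bounds for slice area in terms of the body's covariance}, Proc. Amer. Math. Soc. 79 (1980).
\bibitem{JLV} H. Jiang, Y.~T. Lee and S. Vempala, {\it A generalized central limit conjecture for convex bodies}, Geometric Aspects of Functional Analysis, Springer, 2020.
\bibitem{Kl} B. Klartag, {\it Logarithmic bounds for isoperimetry and slices of convex sets}, Ars Inveniendi Analytica (2023), Paper No. 4.
\bibitem{Lud} M. Ludwig, {\it General affine surface areas}, Adv. Math. 224 (2010).
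\bibitem{LR} M. Ludwig and M. Reitzner, {\it A classification of $SL(n)$ invariant valuations}, Ann. of Math. 172 (2010).
\bibitem{Lu} E. Lutwak, {\it The Brunn--Minkowski--Firey theory II: Affine and geominimal surface areas}, Adv. Math. 118 (1996).
\bibitem{MR} M. Meyer and S. Reisner, {\it A geometric property of the boundary of symmetric convex bodies and convexity of flotation surfaces}, Geom. Dedicata 37 (1991).
\bibitem{MSY} E. Milman, S. Shabelman and A. Yehudayoff, {\it Fixed and periodic points of the intersection body operator}, Invent. Math. (2025).
\bibitem{Sch} R. Schneider, {\it Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge Univ. Press, 2014.
\bibitem{SW1} C. Sch\"utt and E. Werner, {\it The convex floating body}, Math. Scand. 66 (1990).
\bibitem{SW2} C. Sch\"utt and E. Werner, {\it Homothetic floating bodies}, Geom. Dedicata 49 (1994).
\bibitem{St} A. Stancu, {\it The floating body problem}, Bull. London Math. Soc. 38 (2006).
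\bibitem{Stein} E.~M. Stein, {\it Harmonic Analysis}, Princeton Univ. Press, 1993.
\bibitem{WY} E. Werner and D. Ye, {\it On the homothety conjecture}, Indiana Univ. Math. J. 60 (2011).
\bibitem{Ye} D. Ye, {\it On the monotone properties of general affine surface areas under the Steiner symmetrization}, arXiv preprint, 2012.
\end{thebibliography}
\end{document}
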